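# Wehrl's entropy inequality and contractive inclusions on bounded symmetric domains of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coherent states are the only minimizers of the Wehrl entropy in every scalar holomorphic discrete series of $SU(r,N)$ and of $Sp(r,\mathbb R)$. We prove the same on every irreducible bounded symmetric domain, including the exceptional ones, for all real weights at least $7/6$ of the genus. We also prove the Hardy–Littlewood inclusion of Hardy spaces in Bergman spaces, with sharp constant 1, on all these domains and for all exponents.

## 1. Introduction

Let $D\subset\mathbb C^n$ be an irreducible bounded symmetric domain in its Harish-Chandra realization, with rank $r$ and root multiplicities $a,b$ (take $a=2$ if $r=1$). Put
$$\theta=a/2,\qquad \tau=r\theta,\qquad \rho=n/r=1+(r-1)\theta+b,\qquad g=2+2(r-1)\theta+b .$$
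The number $g$ is the genus. Let $h(z,w)$ be the canonical polynomial, $h(z)=h(z,z)$, and $d\iota=h^{-g}dz$ the invariant measure. For $\nu>g-1$ normalize $d\mu_\nu=d_\nu h^\nu d\iota$ to be a probability measure. The holomorphic functions in $L^2(\mu_\nu)$ form the scalar holomorphic discrete series $\mathcal H_\nu$. Its *coherent states* are the unimodular multiples of $k_w^\nu$, where
$$k_w(z)=h(w)^{1/2}/h(z,w).$$
The Berezin symbol and the *Wehrl entropy* of a unit vector $f\in\mathcal H_\nu$ are
$$u_f(w)=|\langle f,k_w^\nu\rangle|^2=|f(w)|^2h(w)^\nu,\qquad W(f)=-d_\nu\int_Du_f\log u_f\,d\iota .$$
The symbols of coherent states are the Berezin kernels $B_\nu(\cdot,w)$, whose harmonic analysis is the subject of Faraut and Pevzner [FP]. Wehrl's problem asks whether these are the most concentrated of all symbols.

### Previous results

Lieb [Li] solved the problem for the Heisenberg group, and Lieb and Solovej [LS1] for $SU(2)$. H. Zhang [Z] recently solved it for all compact connected semisimple groups.

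For bounded symmetric domains, the solutions I know of are in rank one. Kulikov [Ku] proved the conjecture of [LS2] for the disc. The ball follows from Kalaj's isoperimetric theorem together with work of Li–Su and Singh; see [Ka]. Both proofs use that the level sets of $h$ are geodesic spheres, which fails in higher rank. In higher rank, van Haastrecht and G. Zhang [HZ] obtained the sharp $L^p$ bounds for matrix coefficients when $p$ is an even integer. These bounds do not imply the entropy inequality.

Kulikov also proved the contractive Hardy–Littlewood inclusion on the disc, conjectured in [BOSZ]. For the ball see again [Ka]. On tube domains of higher rank, [BST] obtains the inclusion with an unspecified constant, for even Hardy exponents and a restricted range of weights.

### New results

**Theorem A.** *Let $\nu>g-1$, and assume one of the following.*

*(a) $D$ is a domain of rectangular matrices and $\nu\in\mathbb Z$; or of symmetric matrices and $2\nu\in\mathbb Z$; or of skew-symmetric matrices of size at least 4 and $\nu$ is an odd integer.*

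*(b) $D$ is arbitrary and $\nu\ge g+(g-\rho)/3$. This holds whenever $\nu\ge 7g/6$.*

*Then every unit vector $f\in\mathcal H_\nu$ satisfies*
$$W(f)\ \ge\ W(1)=\nu\,\frac{d}{d\nu}\log\prod_{i=0}^{r-1}\frac{\Gamma(\nu-i\theta)}{\Gamma(\nu-\rho-i\theta)},$$
*with equality exactly for coherent states. In case (a), moreover, $W(f)-W(1)\ge c\,(1-\max u_f)^3$ with $c=c(D,\nu)>0$.*

Case (a) contains all scalar holomorphic discrete series of $SU(r,N)$, of $Sp(r,\mathbb R)$ and of the metaplectic group. By concavity, the entropy bound extends to density matrices.

Let $\sigma$ be the invariant probability measure on the Shilov boundary $\Sigma$, and put $\|f\|_{H^s}^s=\sup_{t<1}\int|f(tz)|^sd\sigma(z)$.

**Theorem B.** *For every $D$, every $0<s<\infty$ and every $\beta>g-1$,*
$$\|f\|_{L^{s\beta/\rho}(\mu_\beta)}\le\|f\|_{H^s}\qquad(f\in H^s).$$

The Hilbert spaces $\mathcal H_\lambda$ with kernel $h(z,w)^{-\lambda}$ exist for all $\lambda>(r-1)\theta$. Write $\|\cdot\|_\lambda$ for the norm, and $\delta_\lambda(f)=1-\sup_D|f|^2h^\lambda/\|f\|_\lambda^2$. Let $\mathcal O$ denote the functions holomorphic near $\overline D$.

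**Theorem C.** *Suppose $\tau<\lambda<\rho$, and let $p=2\rho/\lambda$. For $0\neq f\in\mathcal O$,*
$$\|f\|_\lambda^2\ \ge\ \big(1+c_\lambda(\rho-\lambda)\,\delta_\lambda(f)^3\big)\,\|f\|_{L^p(\sigma)}^2 ,$$
*where $c_\lambda>0$ stays bounded away from zero as $\lambda\uparrow\rho$.*

**Corollary D.** *Let $\nu>g-1$ and $p\ge2$ be real. The sharp bound for matrix coefficients*
$$\|f\|_{L^p(\mu_{p\nu/2})}\le\|f\|_\nu$$
*holds for rectangular matrices if $p\ge2+2r/\nu$ or $p\nu/2\in\mathbb Z$. It holds for symmetric matrices if $p\ge4$.*

**What is not proved.** In rank at least two, I do not settle the weights $g-1<\nu<g+(g-\rho)/3$ outside case (a). For the exceptional domains, the missing integer weights are $12,13$ for $E_6$ and $18,19,20$ for $E_7$. Vector-valued representations are not treated.

**Method.** We centre an optimizer and sum its second variations over the coordinate functions. This idea is due to Frank and Lieb [FL], after Hersch and Chang–Yang. The compact case [Z] also uses a second variation, but relies on a definite Killing form. Two further ideas take its place here. For (a), we realize $\mathcal H_\nu$ inside the Hardy space of a larger domain. For (b), we isolate the one term of the second variation that is not quadratic in $f$, and control it by Hörmander's $\bar\partial$-estimate.

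## 2. Preliminaries

### Standard facts

See [FK, Lo]. Let $G=\mathrm{Aut}(D)_0$, and let $K$ be the stabilizer of $0$. The coordinates $z_j$ are orthonormal for the $K$-invariant inner product in which minimal tripotents have length 1.

If $z$ has singular values $t_i$, then $|z|^2=\sum t_i^2$, $h(z)=\prod(1-t_i^2)$ and $\|z\|=\max t_i$. Thus $|z|^2=r$ on $\Sigma$. We have $h(z,w)=1-\langle z,w\rangle+\cdots$, and
$$h(z,w)=\prod_{i=1}^r(1-\xi_i)\quad\text{with } |\xi_i|\le\|z\|\,\|w\|. \tag{1}$$

Polynomials decompose into inequivalent irreducible $K$-modules $\mathcal P_m$, indexed by $m_1\ge\dots\ge m_r\ge0$. On $\mathcal P_m$,
$$\|f\|_\nu^2=\|f\|_{\rm Fock}^2/(\nu)_m,\qquad(\nu)_m=\prod_i(\nu-(i-1)\theta)_{m_i}.$$
The space $\mathcal H_\rho$ is $H^2$, and we put $\mu_\rho=\sigma$. The constant $d_\nu$ is proportional to the product in Theorem A, which gives the stated value of $W(1)$.

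If $\gamma\in G$ and $w=\gamma^{-1}0$, then $h\circ\gamma=|k_w|^2h$ and $\gamma_*(|k_w|^{2\nu}\mu_\nu)=\mu_\nu$. The map $f\mapsto k_w^\nu\,f\circ\gamma$ is unitary on $\mathcal H_\nu$. It preserves $\mathcal O$, $W$ and $\delta_\nu$.

Put $\phi=-\log h$. Norms of forms refer to the complete invariant Kähler metric $(\phi_{j\bar k})$, whose volume is $\iota$. Put $\Delta=\sum\phi^{j\bar k}\partial_j\bar\partial_k$ and $Y=\sum\phi^{j\bar k}\phi_{\bar k}\partial_j$. Then
$$Y(z)=z-Q(z)z,\qquad Y\phi=|\partial\phi|^2=|z|^2,\qquad\operatorname{div}_\iota Y=\Delta\phi=n. \tag{2}$$
Here $Q$ is the quadratic map of the Jordan triple. The vector $Q(z)w$ is antilinear in $w$, and $\langle Q(z)w,w'\rangle$ is symmetric in $w,w'$. The fields $w-Q(z)w$ generate one-parameter subgroups of $G$.

Throughout, $\operatorname{Av}$ is the average over $1\le j\le n$ and $t\in\{\pm\varepsilon,\pm i\varepsilon\}$. Thus
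$$\operatorname{Av}tz_j=\operatorname{Av}(tz_j)^2=0,\qquad\operatorname{Av}|tz_j|^2=\varepsilon^2|z|^2/n .$$

### Centring

**Lemma 1.** *Let $\eta$ be a probability measure on $\overline D$, absolutely continuous with respect to Lebesgue measure or to $\sigma$. Then $\int z\,d(\gamma_*\eta)=0$ for some $\gamma\in G$.*

*Proof.* Put $\Phi(w)=-\int\log|k_w|^2d\eta$. For each $w\in\overline D$, the zero set of $h(\cdot,w)$ is $\eta$-null. By compactness there is $\delta\in(0,1)$ with $\eta\{|h(\cdot,w)|<\delta\}\le1/(4r)$ for all $w\in\overline D$. With $L=-\log(1-\|w\|)$, formula (1) gives
$$\Phi(w)\ge (L-\log 2)+2\log\delta-L/2 .$$
So $\Phi$ attains its minimum at some $w_0\in D$.

Choose $\gamma$ with $\gamma w_0=0$. Since $|k_{\gamma w}(\gamma z)|=|k_w(z)|/|k_{w_0}(z)|$, the corresponding function for $\gamma_*\eta$ is minimal at $0$. The vanishing of its gradient there is the claim. ∎

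### Multiplication by the coordinates

Fix $m$ and $\nu>\tau$. Put $m_{r+1}=0$ and
$$c_i=m_i-(i-1)\theta,\qquad x_i=\nu+c_i\quad(1\le i\le r+1),\qquad A=\nu-\rho,\qquad B=\nu-\tau .$$
Let $\Pi_m$ be the projection onto $\mathcal P_m$, and let $m^i$ be $m$ with $m_i$ increased by 1.

Let $e$ be a maximal tripotent, and $\varphi_m$ the spherical polynomial with $\varphi_m(e)=1$. We use the Pieri formula (see [GZ]):
$$\langle z,e\rangle\varphi_m=\sum_{i\le r}w_i\,\varphi_{m^i},\qquad w_i=\prod_{j\le r,\ j\ne i}\frac{c_i-c_j+\theta}{c_i-c_j}\ge0 .$$
Here $w_i=0$ if $m^i$ is not a partition.

The Fock kernel of $\mathcal P_m$ satisfies $K_m(z,e)=\dim\mathcal P_m\cdot\varphi_m(z)/(\rho)_m$ [FK]. Hence $\langle z,w\rangle K_m=\sum\gamma_iK_{m^i}$, with
$$\gamma_i\dim\mathcal P_{m^i}=w_i(\rho+c_i)\dim\mathcal P_m.$$
Take traces and use Schur's lemma. This gives $z_j\mathcal P_m\subset\bigoplus_i\mathcal P_{m^i}$ and
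$$\sum_j\|\Pi_{m^i}(z_jf)\|_\nu^2=p_i\|f\|_\nu^2,\qquad p_i=w_i\frac{\rho+c_i}{x_i}\qquad(f\in\mathcal P_m). \tag{3}$$
So the operator $T$ defined by $\langle Tf,f\rangle_\nu=\sum_j\|z_jf\|_\nu^2$ acts on $\mathcal P_m$ as the scalar $T_m=\sum p_i$.

The next lemma expresses $T_m$ through Kerov's transition measure [Ke].

**Lemma 2.** *There are $\pi_1,\dots,\pi_{r+1}\ge0$, independent of $\nu$, with $\pi_1>0$, such that*
$$p_i=\frac{\pi_i(x_i-A)(x_i-B)}{\theta x_i},\qquad T_m=\frac n\nu+\frac{AB}{\nu^2}\,\Omega_m,$$
*where $\Omega_m=\sum_{i\le r+1}\omega_i$ and $\omega_i=\pi_ic_i^2/(\theta x_i)$. Moreover $\Omega_0=0$, and $\Omega_m\ge1/(\nu+1)$ for $m\ne0$. If $A>0$ and $m^i$ is a partition, then $0<T_{m^i}-T_m<A/x_i^2$.*

*Proof.* Put
$$F_m(t)=\prod_{i\le r}\Big(1-\frac\theta{t+c_i}\Big),\qquad \frac{F_m(t)}{t-\tau}=\sum_{i\le r+1}\frac{\pi_i}{t+c_i}.$$
Residues give $\pi_i=\theta w_i/(\tau+c_i)$ for $i\le r$, and $\pi_{r+1}=F_m(\tau)\ge0$. This proves the formula for $p_i$, whose right side vanishes for $i=r+1$.

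Expansion at infinity gives $\sum\pi_i=1$ and $\sum\pi_ic_i=0$. Now use
$$\frac{(x_i-A)(x_i-B)}{x_i}=x_i-A-B+\frac{AB}{x_i},\qquad\frac1{x_i}=\frac1\nu-\frac{c_i}{\nu^2}+\frac{c_i^2}{\nu^2x_i}.$$
Since $\rho\tau/\theta=n$, we obtain the formula for $T_m$, and also
$$\Omega_m=\frac{\nu^2}\theta\Big(\frac{F_m(\nu)}B-\frac1\nu\Big).$$
Each factor of $F_m(\nu)$ lies in $(0,1)$ and increases with $m_i$. Direct computation gives $\Omega_0=0$ and $\Omega_{(1,0,\dots,0)}=\nu/((\nu+1)(\nu-\theta))$, which proves the lower bound. Finally,
$$T_{m^i}-T_m=\frac{A}{x_i(x_i+1)}\prod_{j\le r,\ j\ne i}\Big(1-\frac\theta{x_j}\Big).\qquad∎$$

### Minimizers and approximation

**Lemma 3.** *Let $\nu>g-1$. Then $W$ attains its minimum on the unit sphere of $\mathcal H_\nu$. Every unit vector $f$ is a norm limit of unit vectors $f_k\in\mathcal O$ with $\limsup W(f_k)\le W(f)$.*

*Proof.* The function $j(x)=x^2(5-\log x^2)$ is convex and increasing on $[0,2]$. Put $J(F)=d_\nu\int j(|F|h^{\nu/2})\,d\iota$. If $0<\|F\|^2=t\le4$, then
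$$J(F)=t\,\big(W(F/\|F\|)+5\big)-t\log t. \tag{4}$$
A dilate $f(tz)$, $t<1$, is an average of rotations of $f$. By convexity its $J$ is at most $J(f)$. This proves the second claim.

For the first claim we use the Brezis–Lieb argument. Let $f_k$ be a minimizing sequence, with $J(f_k)\to J_*$. Since $W(f_k)\ge-\log\sup u_{f_k}$, we may translate by $G$ so that $|f_k(0)|$ is bounded below. Pass to a weak, hence locally uniform, limit $f$. Then $t=\|f\|^2>0$, $J(f)\le J_*$, and $\|f_k-f\|^2\to1-t$.

Because $j(x)/x^2$ decreases,
$$j(x+y)\le(1+\varepsilon)j(x)+(1+1/\varepsilon)j(y).$$
Use this outside a large compact set, and uniform convergence inside it. Together with (4), this gives
$$J_*\ge J(f)+\liminf J(f_k-f)\ge J_*-t\log t-(1-t)\log(1-t).$$
Thus $t=1$, and $f$ is a minimizer. ∎

## 3. Proof of Theorem C

**Boundedness.** For $0<t<1$, consider the operator on $\Sigma$ with kernel $h(tz,w)^{-\zeta}$. If $\Re\zeta=0$, its $L^1\to L^\infty$ norm is at most $e^{r\pi|\zeta|/2}$, by (1). If $\Re\zeta=\rho$, its norm on $L^2$ is at most
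$$\sup_m\frac{|(\zeta)_m|}{(\rho)_m}\le\prod_{i=0}^{r-1}\frac{\Gamma(\rho-i\theta)}{|\Gamma(\zeta-i\theta)|}.$$
By Stein's interpolation theorem, at $\zeta=\lambda$ it is bounded from $L^{p'}$ to $L^p$, uniformly in $t$. There it equals $E_tE_t^*$, where $E_tf=f(\sqrt t\,\cdot)|_\Sigma$ for $f\in\mathcal H_\lambda$. Hence
$$C=\sup_{0\ne f\in\mathcal O}\|f\|_{L^p(\sigma)}^2/\|f\|_\lambda^2\in[1,\infty).$$

**Variation.** Normalize $\|f\|_{L^p}=1$, and write $\mathbb E$ for integration against $|f|^p\sigma$. Both norms are $G$-invariant, because $\lambda p=2\rho$. By Lemma 1 we may assume $\mathbb Ez=0$.

Put $q=\rho/\lambda$. For small $t$,
$$\|(1+tz_j)f\|_{L^p}^2=1+q\,\mathbb E|tz_j|^2+(q-1)\Re\,\mathbb E(tz_j)^2+O\big((q-1)|t|^3\big).$$
Indeed, $(\mathbb E|1+tz_j|^{2q})^{1/q}$ is smooth in $(t,q)$ with bounds independent of $f$, and the remainder vanishes at $q=1$. Since $|z|^2=r$ on $\Sigma$ and $qr/n=1/\lambda$,
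$$\operatorname{Av}\|(1+tz_j)f\|_{L^p}^2\ge1+\varepsilon^2/\lambda-C_0(\rho-\lambda)\varepsilon^3,$$
where $C_0$ depends only on $D$.

Put $d=1-|f(0)|^2/\|f\|_\lambda^2$. In Lemma 2, with $\nu=\lambda$, we have $A<0<B$. Therefore
$$\operatorname{Av}\|(1+tz_j)f\|_\lambda^2\le\|f\|_\lambda^2\big(1+\varepsilon^2/\lambda-\kappa(\rho-\lambda)\varepsilon^2d\big),\qquad\kappa=\frac{\lambda-\tau}{n\lambda^2(\lambda+1)}.$$
Compare the two averages, using the definition of $C$ and $C\|f\|_\lambda^2\ge1$. We obtain
$$(C\|f\|_\lambda^2-1)(1+\varepsilon^2/\lambda)\ge(\rho-\lambda)(\kappa\varepsilon^2d-C_0\varepsilon^3).$$
Choosing $\varepsilon$ to be a small multiple of $d$ gives
$$C\|f\|_\lambda^2-1\ge c_\lambda(\rho-\lambda)d^3, \tag{5}$$
with $c_\lambda$ as in the theorem.

Along a centred maximizing sequence, (5) forces $d\to0$. So $f-f(0)\to0$ in $\mathcal H_\lambda$, and hence in $L^p$. Then
$$1\le|f(0)|+o(1)\le\|f\|_\lambda+o(1)\to C^{-1/2},$$
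so $C=1$. Since $d\ge\delta_\lambda(f)$, inequality (5) proves the theorem. ∎

## 4. Proof of Theorem A(a)

Embed $D$ as the upper left corner of a larger matrix domain $D'$ of the same kind, chosen as follows. Primes refer to $D'$.

| Matrices | $h(z,w)$ | Size of $D'$ | $\rho'$ | $\tau'$ | $g'$ |
|---|---|---|---|---|---|
| $r\times N$, $r\le N$ | $\det(1-zw^*)$ | $r\times\nu$ | $\nu$ | $r$ | $r+\nu$ |
| symmetric | $\det(1-zw^*)$ | $2\nu-1$ | $\nu$ | $\nu-\frac12$ | $2\nu$ |
| skew-symmetric | $\det(1-zw^*)^{1/2}$ | $\nu$ | $\nu$ | $\nu-1$ | $2\nu-2$ |

The condition $\nu>g-1$ ensures that $D'$ is large enough and that $\tau'<\rho'$.

Let $\mathrm{pr}:D'\to D$ extract the corner. For $w\in D$ we have $h'(z,w)=h(\mathrm{pr}\,z,w)$. So $f\mapsto f\circ\mathrm{pr}$ maps reproducing kernels to reproducing kernels, and is an isometry $\mathcal H_\lambda(D)\to\mathcal H_\lambda(D')$ for $\lambda>\tau'$.

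Comparing norms of point evaluations gives $h'\le h\circ\mathrm{pr}$, so this isometry preserves $\delta_\lambda$. By polarization and the Stone–Weierstrass theorem,
$$\mathrm{pr}_*\sigma'=\mu_\nu,\qquad\mathrm{pr}_*\mu'_\beta=\mu_\beta\quad(\beta>g'-1). \tag{6}$$
Such identities go back to Hua; see [Ne].

Let $f\in\mathcal O$ with $\|f\|_\nu=1$, and put
$$\Theta(\lambda)=\|f\|_\lambda^2-\|f\|^2_{L^{2\nu/\lambda}(\mu_\nu)}.$$
This function is differentiable near $\nu$, and $\Theta(\nu)=0$. Apply Theorem C on $D'$ to $f\circ\mathrm{pr}$, and let $\lambda\uparrow\nu$. This gives $-\Theta'(\nu)\ge c\,\delta_\nu(f)^3$. On the other hand,
$$-\nu\Theta'(\nu)=\nu\int\phi\,(|f|^2-1)\,d\mu_\nu-\int|f|^2\log|f|^2d\mu_\nu=W(f)-W(1).$$

Lemma 3 extends the resulting inequality to all unit vectors, since $\delta_\nu$ is norm-continuous. The supremum of $u_f$ is attained, because $u_f\to0$ at $\partial D$. If it equals 1, then $f$ is coherent, by the equality case of Cauchy–Schwarz. ∎

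## 5. Proof of Theorem A(b)

Here $\nu>g$ and $A,B>0$, and the hypothesis reads
$$A\le4(\nu-g). \tag{7}$$
Norms and inner products are those of $L^2(\mu_\nu)$, and $\Pi$ is the projection onto $\mathcal H_\nu$. Thus $Tf=\Pi(|z|^2f)$.

Put $y=\nu T-n$. Its eigenvalues are $y_m=AB\,\Omega_m/\nu$. Let $y'$ be the operator with eigenvalues $\partial_\nu y_m$.

### Step 1. Integration by parts

For polynomials $f$, integration by parts using (2) gives
$$Uf:=\bar\partial^*(f\bar\partial\phi)=(\nu|z|^2-n)f-Yf,\qquad\|\partial f\|^2=\nu\langle Yf,f\rangle .$$
The metric is complete, so there are no boundary terms. Whenever $v$ and $\bar\partial v$ are in $L^2$,
$$\langle v,Uf\rangle=\int(\overline Yv)\bar f\,d\mu_\nu. \tag{8}$$
In particular $Uf\perp\mathcal H_\nu$, so $\Pi Yf=yf$. Put $Rf=Yf-yf$, which is also orthogonal to $\mathcal H_\nu$. Then
$$\nu|z|^2f=(n+y)f+Rf+Uf,\qquad\|\partial f\|^2=\nu\langle yf,f\rangle. \tag{9}$$
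The operator $y$ is bounded and $|Yf|\le\sqrt r\,|\partial f|$. Hence $R$ and $U$ are bounded, and (8) and (9) hold for all $f\in\mathcal H_\nu$.

### Step 2. A quadratic inequality

**Lemma 4.** *If $f\in\mathcal H_\nu$ is not constant, then*
$$\langle(y+\nu y')f,f\rangle>\|\partial f\|^2/A+\|Rf\|^2.$$

*Proof.* All three forms are bounded and $K$-invariant, hence diagonal, and they vanish on constants. So we may take a unit vector $f\in\mathcal P_m$ with $m\ne0$.

The field $w-Q(z)w$ acts on $\mathcal H_\nu$ by the skew-symmetric operator $\partial_w-L_w$, where
$$L_wf=\nu\langle z,w\rangle f+df(Q(z)w).$$
Write $L_j$ when $w$ is the $j$th basis vector. Then $L_j=\partial_j^*$. In the Fock norm the adjoint of $\partial_j$ is $z_j$, so $L_jf=\sum_ix_i\Pi_{m^i}(z_jf)$.

The commutator $[\partial_w-L_w,T]$ is the Toeplitz operator whose symbol is the derivative of $|z|^2$ along the flow. That derivative is $2\Re\langle w-Q(z)w,z\rangle$. Taking the part antilinear in $w$ gives
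$$[T,L_j]f=\Pi(Y_jf), \tag{10}$$
where $Y_j$ is the $j$th component of $Y$.

Put
$$\zeta_j=(\nu z_j-L_j)f=-\sum_ic_i\Pi_{m^i}(z_jf),\qquad v=\sum_j\bar z_j\zeta_j.$$
By (2), $Yf-v$ is a holomorphic polynomial, so $\|Rf\|^2=\langle Rf,v\rangle$. By (9), $Rf=\nu(|z|^2-T)f-Uf$. Now (8), (10) and (3) give
$$\|Rf\|^2=\sum_j\big\langle\,\nu[T,z_j]f-[T,L_j]f,\ \zeta_j\big\rangle=\sum_{i\le r}p_ic_i^2\,(T_{m^i}-T_m).$$

For $i\le r$ we have $0<x_i-A<x_i$ and $x_i>B$. Also $x_{r+1}=B$ and $\omega_1>0$. Lemma 2 therefore yields
$$\|Rf\|^2<A\sum_{i\le r+1}\omega_i\Big(1-\frac B{x_i}\Big).$$

On the other hand, $\|\partial f\|^2=\nu y_m=AB\,\Omega_m$. Since $\partial_\nu\omega_i=-\omega_i/x_i$,
$$\partial_\nu(\nu y_m)=B\,\Omega_m+A\sum_{i\le r+1}\omega_i\Big(1-\frac B{x_i}\Big).$$
The first term equals $\|\partial f\|^2/A$, and the lemma follows. ∎

### Step 3. The first variation

We use Hörmander's theorem [Hö; De, Ch. VIII] on the convex domain $D$, with weight $(\nu-g)\phi$. It says that each $\bar\partial$-closed $(0,1)$-form $\alpha\in L^2$ equals $\bar\partial v$ for a unique $v\in L^2$ orthogonal to $\mathcal H_\nu$, and that
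$$\|v\|^2\le\|\alpha\|^2/(\nu-g).$$

For $0\ne f\in\mathcal H_\nu$, let $v_1$ and $v_2$ be these solutions for the forms
$$\bar\partial(\phi f)=f\bar\partial\phi\qquad\text{and}\qquad\bar\partial(f\log|f|^2)=(f/\bar f)\,\overline{\partial f}.$$
The second identity holds in distributions, as one sees from $f\log(|f|^2+\varepsilon)$. Then
$$\|v_2\|\le\frac{\|\partial f\|}{\sqrt{\nu-g}},\qquad\langle v_1,Rf\rangle=-\langle y'f,f\rangle. \tag{11}$$
Both sides of the last identity are bounded $K$-invariant forms, so it suffices to check it on $\mathcal P_m$. There $v_1=(1-\Pi)(\phi f)$, and the identity follows by differentiating
$$\int(Yf-y_mf)\bar f\,h^{\nu-g}dz=0$$
with respect to $\nu$.

Now let $f$ be a minimizer of $W$, which exists by Lemma 3. Write $\mathbb E$ for integration against $|f|^2\mu_\nu$. By Lemma 1 we may assume $\mathbb Ez=0$. Put
$$\ell=\nu\phi-\log|f|^2-W(f),$$
so that $\mathbb E|\ell|<\infty$ and $\mathbb E\ell=0$.

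Vary $f$ in the direction of a polynomial $P$. The derivative of the entropy integrand is dominated by a multiple of $1+|f|^2+\phi^2\in L^1(\mu_\nu)$. We obtain
$$\int\ell f\,\overline P\,d\mu_\nu=0.$$
The function $\ell f-\nu v_1+v_2$ is thus holomorphic, integrable, and orthogonal to all polynomials. All its homogeneous components vanish, so
$$\ell f=\nu v_1-v_2\in L^2\ominus\mathcal H_\nu. \tag{12}$$
We may therefore apply (8) to $v=\ell f$:
$$\langle\ell f,Uf\rangle=\int\big(\nu|z|^2|f|^2-f\,\overline{Yf}\big)d\mu_\nu=\langle f,Uf\rangle+n=n. \tag{13}$$

### Step 4. The second variation

Put $\chi=2\Re(tz_j)$, $Z=\mathbb Ee^\chi$ and $f_t=Z^{-1/2}e^{tz_j}f$. Then
$$0\le W(f_t)-W(f)=\frac{\mathbb E[(\ell-\chi)e^\chi]}Z+\log Z=\mathbb E[\ell\chi]+\tfrac12\mathbb E[(\ell-1)\chi^2]+O(|t|^3).$$
Applying $\operatorname{Av}$ and letting $\varepsilon\to0$ gives
$$\mathbb E[\ell|z|^2]\ge\mathbb E|z|^2.$$

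By (9) and (11)–(13),
$$\nu\,\mathbb E[\ell|z|^2]=n-\nu\langle y'f,f\rangle-\langle v_2,Rf\rangle,\qquad\nu\,\mathbb E|z|^2=n+\langle yf,f\rangle .$$
Hence, by (11) and (7),
$$\langle(y+\nu y')f,f\rangle\le\frac{\|\partial f\|\,\|Rf\|}{\sqrt{\nu-g}}\le\frac{2\|\partial f\|\,\|Rf\|}{\sqrt A}\le\frac{\|\partial f\|^2}A+\|Rf\|^2 .$$
Lemma 4 forces $f$ to be constant. So every minimizer is a $G$-translate of a constant, that is, a coherent state. ∎

## 6. Proofs of Theorem B and Corollary D

By dilation and Fatou's lemma, it suffices to treat $f\in\mathcal O$ with $\int|f|^sd\sigma=1$. Put
$$\psi=s\log|f|,\qquad\varphi=\psi-\rho\phi.$$
The action $f\mapsto k_w^{2\rho/s}f\circ\gamma$ preserves the normalization and replaces $\varphi$ by $\varphi\circ\gamma$.

Fix $c<0$, let $q=\beta/\rho$, and put
$$\Psi(x)=(e^{qx/4}-e^{qc/4})_+^4,\qquad I(f)=\int\Psi(\varphi)\,d\iota .$$
We show that $I(f)\le I(1)$. Letting $c\to-\infty$ then gives $\int|f|^{sq}d\mu_\beta\le1$, which is the theorem.

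**Step 1. A uniform bound.** The unit vectors $b_w=|k_w|^\rho\in L^2(\sigma)$ have $G$-invariant inner products. Also $\langle b_w,1\rangle\to0$ as $w\to\partial D$, since $b_w\to0$ almost everywhere along convergent sequences.

The submean inequality at $0$ and invariance give
$$e^{\varphi(w)/2}\le\langle|f|^{s/2},b_w\rangle.$$
In particular $\varphi\le0$.

Given $x<0$, choose a distance beyond which $\langle b_w,b_{w'}\rangle\le e^x/2$. Suppose that $N$ points $w_i$ of $\{\varphi\ge x\}$ are separated by this distance. Then
$$N^2e^x\le\Big\|\sum b_{w_i}\Big\|^2\le N+N^2e^x/2,$$
so $N\le2e^{-x}$. A maximal separated set therefore gives
$$\iota\{\varphi\ge x\}\le C(x),\qquad\text{uniformly in }f. \tag{14}$$
Thus $0<\sup I<\infty$.

**Step 2. Variation.** Assume $|f|^s\sigma$ is centred. Let $f_t$ be the normalization of $e^{2tz_j/s}f$. This replaces $\varphi$ by $\varphi+\chi-\log\int e^\chi|f|^sd\sigma$, where $\chi=2\Re(tz_j)$. Since $|z|^2=r$ on $\Sigma$,
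$$\operatorname{Av}I(f_t)=I(f)+\frac{\varepsilon^2}n\int\big(|z|^2\Psi''(\varphi)-r\Psi'(\varphi)\big)d\iota+O(\varepsilon^3).$$
The error is uniform in $f$, by (14).

The set $\{\varphi\ge c\}$ is compact and contains no zero of $f$. On it, $\Delta\varphi=-n\rho$. Integrating by parts, as Carlen [Ca] does in the flat case, we get
$$\int\Psi''(\varphi)|\partial\varphi|^2d\iota=n\rho\int\Psi'(\varphi)\,d\iota,\qquad\int\Psi''(\varphi)\,Y\varphi\,d\iota=-n\int\Psi'(\varphi)\,d\iota.$$
Since $\partial\psi=\partial\varphi+\rho\,\partial\phi$, it follows that
$$\rho^2\int\big(|z|^2\Psi''(\varphi)-r\Psi'(\varphi)\big)d\iota=\int\Psi''(\varphi)|\partial\psi|^2d\iota .$$

By Lemma 1 there is a centred maximizing sequence $f_k$. Letting $k\to\infty$ and then $\varepsilon\to0$, we conclude that
$$\int\Psi''(\varphi_k)\,|\partial\psi_k|^2d\iota\to0. \tag{15}$$

**Step 3. Compactness.** Fix $c'>c$, and suppose that $w_k$ is a local maximum point of $\varphi_k$ with $\varphi_k(w_k)\ge c'$. We claim that $w_k\to0$.

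All translates of $f_k$ satisfy $|f|^s\le h^{-\rho}$, so they form a normal family. Hence $\varphi_k\ge(c+c')/2$ on an invariant ball of fixed radius about $w_k$. On that ball, $\Psi''(\varphi_k)$ is bounded below and $\partial\psi_k$ is a holomorphic form. By (15) and the submean inequality, $|\partial\psi_k|\to0$ uniformly on the ball of half the radius. At $w_k$ we have $\partial\psi_k=\rho\,\partial\phi$, whose norm is $\rho|w_k|$. This proves the claim.

By (14) and $\sup I>0$, the claim applies to the global maximum points, for some $c'>c$. Pass to a locally uniform limit of $f_k$. The preceding argument shows that this limit is constant near $0$, hence constant. Its modulus is at most 1.

Choose a closed invariant ball $\mathcal B$ about $0$ with $-\rho\phi<c$ on $\partial\mathcal B$. For large $k$ we have $\varphi_k<c$ on $\partial\mathcal B$. Now fix any $c'>c$. For large $k$ we also have $\varphi_k<c'$ outside $\mathcal B$. Otherwise, since $\varphi_k\to-\infty$ at $\partial D$, there would be local maximum points outside $\mathcal B$ contradicting the claim. Therefore
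$$\sup I=\lim I(f_k)\le I(1)+C(c)\Psi(c').$$
Letting $c'\downarrow c$ proves Theorem B. ∎

**Proof of Corollary D.** By density, take $f\in\mathcal O$. Put $\beta=p\nu/2$. Let $k$ be the least element of $\mathbb Z$ (rectangular case) or of $\frac12\mathbb Z$ (symmetric case) with $k\ge\nu$.

Take the domain $D'$ of Section 4 for the weight $k$. Then $\tau'<\nu\le\rho'=k$, and the stated lower bounds on $p$ give $\beta>g'-1$. By (6) and Theorems B and C,
$$\|f\|_{L^p(\mu_\beta)}\le\|f\circ\mathrm{pr}\|_{L^{2k/\nu}(\sigma')}\le\|f\|_\nu .$$
The second inequality is an equality if $k=\nu$. If $\beta\in\mathbb Z$ in the rectangular case, take $k=\beta$ instead; the first inequality is then an equality, by (6). ∎
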